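\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\la}{\lambda}
\newcommand{\un}{\underline}
\newcommand{\I}{\mathbb{I}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\aH}[1]{\mathcal{H}^{\mathrm{aff}}_{#1}}
\newcommand{\Hn}{\mathcal{H}_n}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Ch}{\operatorname{Ch}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\br}[1]{\langle #1\rangle}

\begin{document}

\title[Irreducible characters of Hecke-Clifford superalgebras]{Irreducible characters of Hecke-Clifford superalgebras beyond the completely splittable case}
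\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $h$ be odd. We determine the characters of all irreducible modules $M(\la)$ with $\la_1\le h$ for the Hecke-Clifford superalgebras at a primitive $h$-th root of unity, and for the spin symmetric groups in characteristic $h$. This gives a spin version of Mathieu's dimension formula. These modules exist in every rank, although only finitely many of them are completely splittable. They belong to a family of irreducible modules over the affine Hecke-Clifford superalgebras which we classify by crossingless matchings with a wall. As a second application, we prove the cell transfer conjecture of Lam and Pylyavskyy on Schur $Q$-positivity.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{}
In characteristic $p$, Mathieu \cite{M} found the dimensions of an infinite family of irreducible representations of the symmetric groups. By Kleshchev \cite{K1}, these are the completely splittable representations, on which the Jucys-Murphy elements are diagonalizable. The corresponding spin representations were classified by Wan \cite{Wan}. Chen and Wan \cite{CW} treated the Hecke-Clifford superalgebras $\Hn$ at roots of unity and deduced a semisimplicity criterion, which has since been extended to all levels \cite{LS}.

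When the order $h$ of the root of unity is odd, and in particular for the spin symmetric groups, these classifications have a feature that Mathieu's family does not. They contain only finitely many modules, even if all $n$ are taken together, because the labels are strict partitions with all parts less than $h$. Here we determine the characters of a larger family, which has members for every $n$ and meets blocks of arbitrarily large weight.

\subsection{}
The irreducible $\Hn$-modules $M(\la)$ are labelled by the restricted $h$-strict partitions of $n$ \cite{BK}. Let $\Xi$ be the set of strict partitions with all parts less than $h$. For $n>0$, the labels with $\la_1\le h$ are the partitions $\la=(h^d,\xi)$ with $d\ge0$ and $\emptyset\ne\xi\in\Xi$. For $\alpha\in\Z_{>0}^k$ with sum $n$, put
\[
g_\alpha=\frac{n!}{\alpha_1!\cdots\alpha_k!}\prod_{r<s}\frac{\alpha_r-\alpha_s}{\alpha_r+\alpha_s}.
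\]
If $\eta\in\Xi$ has $k$ parts and $n=|\eta|+dh$ with $d\ge 0$, put
\[
G_n(\eta)=(-1)^{(k-1)d}\sum_{\gamma\in\Z_{\ge0}^k,\ |\gamma|=d}g_{\eta+h\gamma},
\]
and put $G_n(\eta)=0$ for all other $n$.

\begin{thm}\label{thm:A}
Let $\la=(h^d,\xi)$ have size $n$, and let $k\ge1$ be the number of parts of $\xi$.
\begin{enumerate}
\item The weights of $M(\la)$ and their multiplicities are given by Theorem~\ref{thm:finite}. All multiplicities are powers of $2$, and they depend only on $h$ and $\la$.
\item We have
\[
\dim M(\la)=2^{\,n-\lfloor k/2\rfloor}\sum_{\eta\in\Xi}c_{\xi\eta}\,G_n(\eta),
\]
where $(c_{\xi\eta})$ is the inverse of the unitriangular $0$--$1$ matrix in Definition~\ref{def:fit}. This matrix does not depend on $n$.
\item If no two parts of $\xi$ add up to $h$, the sum in \textup{(2)} is the single term
\[
G_n(\xi)=\frac{(-1)^{(k-1)d}}{h^k}\sum_{x}x_1^{-\xi_1}\cdots x_k^{-\xi_k}\,(x_1+\cdots+x_k)^n\prod_{r<s}\frac{x_r-x_s}{x_r+x_s},
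\]
where $x$ runs over all $k$-tuples of complex $h$-th roots of unity.
\end{enumerate}
\end{thm}

When $h=p$ is prime, the theorem applies to the double covers of $\mathfrak S_n$ in characteristic $p$, and Theorem~\ref{thm:char} expresses the Brauer characters in question through ordinary spin characters. The case $k=1$ gives basic spin modules, which go back to Wales \cite{Wal}.

\subsection{}
We deduce Theorem~\ref{thm:A} from a result on the affine superalgebra $\aH n$. Write $h=2\ell+1$. A weight is a word in the letters $0,\dots,\ell$, and we read it as a list of instructions for moving particles along $\ell$ sites. Given initial occupation numbers $a\in\{0,1,2\}^\ell$, a word is \emph{$a$-bounded} if all occupation numbers remain in $\{0,1,2\}$. A module is $a$-bounded if all its weights are. Every $a$-bounded word $\un i$ draws a crossingless diagram in a rectangle, one side of which is a wall. Erasing its $o(\un i)$ circles and wall-to-wall arcs leaves the \emph{reduced diagram} of $\un i$. Precise definitions are in subsection~\ref{subsec:diagrams}.

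\begin{thm}\label{thm:B}
The irreducible $a$-bounded $\aH n$-modules of content $\beta$ are in bijection with the reduced diagrams $t$ of the $a$-bounded words of content $\beta$. The module attached to $t$ has character
\[
\chi_t=\sum 2^{\,o(\un i)}\,[\un i],
\]
summed over the $a$-bounded words of content $\beta$ with reduced diagram $t$.
\end{thm}

\subsection{}
Theorem~\ref{thm:B} has a consequence for symmetric functions. For strict partitions $\la,\rho$, let $\la\vee\rho$ and $\la\wedge\rho$ be their componentwise maximum and minimum.

\begin{thm}\label{thm:C}
For all strict partitions $\mu\subseteq\la$ and $\pi\subseteq\rho$, the difference
\[
Q_{(\la\vee\rho)/(\mu\vee\pi)}\,Q_{(\la\wedge\rho)/(\mu\wedge\pi)}-Q_{\la/\mu}\,Q_{\rho/\pi}
\]
is a nonnegative linear combination of Schur $Q$-functions.
\end{thm}

This was conjectured by Lam and Pylyavskyy \cite{LP}, and we know of no earlier proof. The analogous statement for Schur functions is a theorem of Lam, Postnikov and Pylyavskyy \cite{LPP}.

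\subsection{}
Several ingredients have precedents. The functions $\chi_t$ are relatives of the Temperley-Lieb immanants of \cite{RS} and the pfaffinants of \cite{LP}, and our pictures are ladder diagrams in the sense of \cite{CKM}. In type $A$, related character formulas appear in \cite{BS,Gu}. The matrix in Definition~\ref{def:fit} should be compared with Brundan's formula \cite{Br} for $\mathfrak q(n)$ in characteristic zero. Lemma~\ref{lem:based} adapts an argument from the theory of cuspidal modules \cite{KR,TW}. The tree-valued height functions in subsection~\ref{subsec:wall} are a known combinatorial device; see \cite{Ch}. The positivity in \cite{LPP} comes from Kazhdan-Lusztig theory. Here it comes from Theorem~\ref{thm:B}, whose proof uses no geometry and works in every characteristic other than $2$.

\subsection{}
Section~\ref{sec:basics} collects the character theory that we need. In Section~\ref{sec:words} we solve the Serre relations on bounded words. Theorems~\ref{thm:B}, \ref{thm:A} and \ref{thm:C} are proved in Sections~\ref{sec:class}, \ref{sec:finite} and \ref{sec:Q}, respectively.

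Throughout, $h=2\ell+1\ge3$ and $\mathbb F$ is an algebraically closed field of characteristic not $2$. Either $q\in\mathbb F$ is a primitive $h$-th root of unity (the quantum case), or $q=1$ and $\operatorname{char}\mathbb F=h$ (the degenerate case). We do not treat even $h$.

\section{Basics on characters of $\aH n$}\label{sec:basics}

\subsection{Weights and characters}
In the quantum case, $\aH n$ is the affine Hecke-Clifford superalgebra of \cite{JN}, with generators $T_r,C_r,X_r^{\pm1}$ as in \cite[\S2.2]{CW}. In the degenerate case it is the affine Sergeev superalgebra \cite{N}, in which generators $x_r$ replace $X_r^{\pm1}$. The subalgebra $\Hn$ generated by the $T_r$ and $C_r$ is also the quotient of $\aH n$ by $X_1-1$ (resp.\ $x_1$). In the degenerate case $\Hn$ is the Sergeev superalgebra, the tensor product of the twisted group algebra of $\mathfrak S_n$ with a Clifford algebra.

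Put $\I=\{0,\dots,\ell\}$ and $\mathtt q(i)=2(q^{2i+1}+q^{-2i-1})/(q+q^{-1})$ (resp.\ $\mathtt q(i)=i(i+1)$). For a word $\un i=i_1\cdots i_n\in\I^n$, let $M_{\un i}$ be the simultaneous generalized eigenspace in $M$ on which $X_r+X_r^{-1}$ (resp.\ $x_r^2$) has eigenvalue $\mathtt q(i_r)$. By a module we mean a finite dimensional supermodule which is the sum of these spaces. This includes all finite dimensional $\Hn$-supermodules. Isomorphisms may be odd.

A word $\un i$ is a \emph{weight} of $M$ if $M_{\un i}\neq0$. Its \emph{content} is $\beta=(n_0,\dots,n_\ell)$, where $n_j$ is the number of letters $j$. The character of $M$ is
\[
\ch M=\sum_{\un i}2^{\lfloor n_0/2\rfloor-n}\dim M_{\un i}\;[\un i].
\]
The coefficient is the composition length of $M_{\un i}$ over the subalgebra generated by the $C_r$ and the polynomial generators. We call it the \emph{multiplicity} of $\un i$. We often view $\ch M$ as a function on words.

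The Serre elements of type $A_{2\ell}^{(2)}$ are the following combinations of words:
\begin{align}
&ij-ji &&(|i-j|>1),\label{S0}\\
&jji-2\,jij+ijj &&(|i-j|=1,\ j\ne0,\ i\ne\ell),\label{S1}\\
&jjji-3\,jjij+3\,jijj-ijjj &&(\ell>1,\ (j,i)=(0,1)\text{ or }(\ell-1,\ell)),\label{S2}\\
&\textstyle\sum_{r=0}^5(-1)^r\binom5r\,j^{5-r}i\,j^r &&(\ell=1,\ (j,i)=(0,1)).\label{S3}
\end{align}
Let $K(\beta)$ be the space of $\mathbb Q$-valued functions on words of content $\beta$ whose linear extension vanishes on $\un u\,S\,\un v$ for all Serre elements $S$ and all words $\un u,\un v$. We use the following facts from \cite[\S\S4, 5, 7]{BK}; see also \cite[Part II]{K2}.

\begin{thm}\label{thm:BK}
\leavevmode
\begin{enumerate}
\item All weights of an irreducible module have the same content. The characters of the irreducible modules of content $\beta$ form a basis of $K(\beta)$.
\item Let $M$ be irreducible, and let $m=\epsilon_j(M)$ be maximal such that some weight of $M$ ends in $j^m$. Then $\un u\mapsto \ch M(\un u\,j^m)/m!$ is the character of an irreducible module $\tilde e_j^mM$. This module, together with $j$ and $m$, determines $M$.
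\item The weights of $\ind(M\boxtimes N)$, counted by dimension, are the shuffles of the weights of $M$ and $N$. The irreducible $\aH m\otimes\aH n$-modules are the modules $M\circledast N$ with $M,N$ irreducible, where $M\boxtimes N$ consists of one or two copies of $M\circledast N$.
\item Twisting by an automorphism of $\aH n$ reverses all words in a character.
\end{enumerate}
\end{thm}

\subsection{Constituents of a virtual character}

\begin{lem}\label{lem:based}
Let $\theta:\Z^{\I}\to\Z$ be linear and let $c\in\Z$. Write $\varphi\in K(\beta)$ as $\sum_M m_M\ch M$, with distinct irreducible $M$ and all $m_M\ne0$. Suppose that $\varphi$ vanishes on each word having a prefix whose content $\gamma$ satisfies $\theta(\gamma)>c$. Then no such word is a weight of any of the modules $M$.
\end{lem}

\begin{proof}
Among the contents of prefixes of weights of the modules $M$, choose $\gamma$ with $\theta(\gamma)$ maximal and, subject to this, of maximal length $m$. For a module $N$, let $N^\gamma$ be the sum of the $N_{\un i}$ such that $\un i$ has a prefix of content $\gamma$. This defines an exact functor to $\aH m\otimes\aH{n-m}$-modules.

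Suppose that $M^\gamma$ has an irreducible submodule $M'\circledast M''$. Then $M$ is a quotient of $N=\ind(M'\circledast M'')$. By the choice of $\gamma$, we have $\theta\le\theta(\gamma)$ on prefixes of weights of $M'$, and $\theta<0$ on nonempty prefixes of weights of $M''$. So a shuffle has a prefix of content $\gamma$ only if it is a concatenation, and $N^\gamma=M'\circledast M''$. Hence $M^\gamma=M'\circledast M''$, and $M$ is the only composition factor of $N$ which survives the functor.

The nonzero $M^\gamma$ are therefore irreducible and pairwise non-isomorphic, so their characters are linearly independent. Thus $\varphi$ is nonzero on a word with a prefix of content $\gamma$, and $\theta(\gamma)\le c$.
\end{proof}

\section{Bounded weights and their diagrams}\label{sec:words}

\subsection{Diagrams}\label{subsec:diagrams}
Fix a \emph{state} $a\in\{0,1,2\}^\ell$, and put $a_j$ particles on site $j$ for $1\le j\le\ell$. The letters of a word act from left to right, as follows.
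\begin{itemize}
\item The letter $0$ adds a particle to site $1$.
\item A letter $j$ with $0<j<\ell$ moves a particle from site $j$ to site $j+1$.
\item The letter $\ell$ removes two particles from site $\ell$.
\end{itemize}
The word is \emph{$a$-bounded} if every site always holds $0$, $1$ or $2$ particles. Its final state $b$ depends only on $a$ and the content $\beta$. Two contents give the same $b$ exactly when they differ by a multiple of $\delta=(2,\dots,2,1)$, which has length $h$.

The \emph{diagram} of an $a$-bounded word $\un i$ is drawn in $[0,\ell+1]\times[0,n+1]$, with time running upwards. If $i_r=j<\ell$, draw the horizontal segment from $(j,r)$ to $(j+1,r)$. Draw the vertical line $x=j$ during the periods when site $j$ holds exactly one particle. The letter $\ell$ draws nothing. A horizontal segment changes the parity at each site it touches, so we obtain disjoint curves. They end on the bottom side at the sites with $a_j=1$, on the top side at the sites with $b_j=1$, and at $n_0$ points on the \emph{wall} $x=0$.

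A curve with both ends on the wall is a \emph{wall arc}, and a curve with exactly one end there is a \emph{wall strand}. Let $o(\un i)$ be the total number of circles and wall arcs. The \emph{matching} of $\un i$ is the induced pairing of all endpoints. The \emph{reduced diagram} records only which top and bottom points are joined to each other and which are joined to the wall.

\begin{example}
For $\ell=2$ and $a=(0,0)$, the words $0010$ and $0100$ have the diagrams below. They have different matchings but the same reduced diagram $t$, and $\chi_t=2[0010]+2[0100]$.
\[
\begin{tikzpicture}[xscale=0.6,yscale=0.35]
\draw[gray] (0,0) rectangle (3,5); \draw[line width=2pt] (0,0)--(0,5);
\draw[thick] (0,1)--(1,1)--(1,2)--(0,2);
\draw[thick] (0,4)--(1,4)--(1,3)--(2,3)--(2,5);
\begin{scope}[xshift=5cm]
\draw[gray] (0,0) rectangle (3,5); \draw[line width=2pt] (0,0)--(0,5);
\draw[thick] (0,1)--(1,1)--(1,2)--(2,2)--(2,5);
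\draw[thick] (0,3)--(1,3)--(1,4)--(0,4);
\end{scope}
\end{tikzpicture}
\]
\end{example}

Let $K_a(\beta)\subseteq K(\beta)$ be the subspace of functions supported on $a$-bounded words. The rest of this section proves the following.

\begin{prop}\label{prop:basis}
The functions $\chi_t$ of Theorem~\ref{thm:B} form a basis of $K_a(\beta)$.
\end{prop}

\subsection{The frame}
The \emph{$j$-th track} of a word is its subword in the letters $j-1$ and $j$. Boundedness is a separate condition on each track. For $a$-bounded words of content $\beta$, the $\ell$-th track is forced. For $j<\ell$, cut the $j$-th track at the moments when site $j$ holds one particle. The pieces are \emph{pairs}, each consisting of one letter $j-1$ and one letter $j$, apart from possibly one forced letter at each end. The order within each pair is arbitrary.

Every choice of tracks comes from a word: start with one track and insert the remaining letters, working outwards. Words with the same tracks differ only by commuting letters $i,j$ with $|i-j|>1$. A factor of one track can be kept as a factor of the word, provided that no adjacent track has another letter between two of its letters.

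Now redraw the diagram in a tall enough rectangle, with the $m$-th letter $j$ at height $m-\sum_{r\le j}(a_r-1)$ for each $j<\ell$. The two letters of a pair then meet in a point, and consecutive pieces of a track have consecutive heights. The result is a subgraph $\Gamma$ of the square lattice, the \emph{frame}, which depends only on $a$ and $\beta$. It has a $4$-valent vertex for each pair, and we do not count its $2$-valent points as vertices.

Ordering a pair amounts to \emph{smoothing} its vertex: the earlier letter is joined to the edge below, and the later letter to the edge above. So the smoothings $\sigma$ of $\Gamma$ correspond to the commutation classes of $a$-bounded words of content $\beta$, and they reproduce their diagrams.

A face of $\Gamma$ is \emph{outer} if it meets the boundary of the rectangle, and \emph{inner} otherwise. Every inner face is a unit square between two consecutive letters $j$, with $0<j<\ell$. At each vertex, a smoothing \emph{closes} two opposite corners and joins the other two. A face is \emph{closed} if all its corners are closed. A \emph{region} of $\sigma$ is a component of the complement of its curves. A \emph{flip at} an inner face $F$ changes the smoothing at one vertex of $F$, subject to $F$ being closed either before or after the change. Flips preserve the matching.

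Consider the following moves between $a$-bounded words.
\begin{itemize}
\item[(M0)] $ij\leftrightarrow ji$, for $|i-j|>1$.
\item[(M1)] $jji\leftrightarrow jij$ and $ijj\leftrightarrow jij$, for $|i-j|=1$, $0<j<\ell$ and $i<\ell$.
\item[(M2)] $0010\leftrightarrow0100$, for $\ell>1$.
\end{itemize}
Up to (M0), the moves (M1) are exactly the flips. Call two words, or two smoothings, \emph{equivalent} if they are related by a sequence of moves.

\begin{lem}\label{lem:moves}
The moves preserve the reduced diagram. A function $\varphi$ supported on $a$-bounded words of content $\beta$ lies in $K(\beta)$ if and only if $2^{-o}\varphi$ is constant on equivalence classes.
\end{lem}

\begin{proof}
We list the $a$-bounded terms of each $\un u\,S\,\un v$. In \eqref{S0}, both terms or neither are bounded, and they give the same smoothing.

Consider \eqref{S1} with $j<\ell$. In a bounded word with a factor $jji$ or $ijj$, the letter $i$ forms a pair with the adjacent $j$, so the word with $jij$ is bounded too. In a bounded factor $jij$, exactly one of $ji$ and $ij$ is a pair. So either no term is bounded, or the bounded terms are $jij$ and exactly one other. The factor $jj$ draws a circle, which (M1) merges with another curve. This keeps the reduced diagram and lowers $o$ by one. The relation thus says that $2^{-o}\varphi$ is invariant under (M1).

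In \eqref{S2} with $(j,i)=(0,1)$, the terms containing $000$ are not bounded. The other two are bounded together, and have the same reduced diagram and the same value of $o$. This gives (M2). Each remaining Serre element changes some occupation number by $3$, so it contributes no bounded term.
\end{proof}

It remains to show that smoothings with the same reduced diagram are equivalent. If $\ell=1$ there is only one smoothing, so we assume $\ell>1$ until the end of the section.

\subsection{Smoothings with the same matching}
For the sake of induction, in this subsection $\Gamma$ may be any finite graph drawn in the rectangle with $4$-valent interior vertices and $1$-valent boundary vertices. Closed curves without vertices are allowed.

\begin{lem}\label{lem:prune}
Let $O$ be a face in a region $R$ of $\sigma$, and suppose that all other faces in $R$ are inner. Let $\widehat R$ be the union of $R$ with those components of its complement that do not meet the boundary of the rectangle. Then $O$ can be made closed by flips at faces in $\widehat R$ other than $O$.
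\end{lem}

\begin{proof}
The faces in $R$ are the nodes of a connected graph, whose edges are the vertices of $\Gamma$ at which $\sigma$ joins two of their corners. We use induction first on the number of faces in $\widehat R$, and then on the number of edges of this graph. If there is no edge, $O$ is closed. If the graph is a tree with an edge, a flip at a leaf $F\ne O$ detaches $F$.

Otherwise let $v$ be an edge lying on a cycle. The cycle gives a simple closed curve in $R$ through $v$. Of the two closed corners at $v$, one belongs to a face $S$ inside this curve and the other to a face outside it. If $R'$ is the region of $S$, then $\widehat{R'}$ lies inside the curve and is contained in $\widehat R\setminus R$. By induction we can close $S$ by flips at faces in $\widehat{R'}$ other than $S$. None of these faces has a corner at $v$. So we may change the smoothing at $v$ by a flip at $S$, and then undo the earlier flips. The net effect is to change $\sigma$ at $v$ only.

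In both cases the graph loses an edge and $\widehat R$ does not grow.
\end{proof}

\begin{lem}\label{lem:matching}
Two smoothings with the same matching are related by flips.
\end{lem}

\begin{proof}
We use induction on the number of edges and vertex-free closed curves of $\Gamma$. If $\Gamma$ has boundary vertices, two consecutive ones are matched; let $O$ be the face containing the piece of boundary between them. Otherwise let $O$ be the only outer face. In both smoothings, all other faces in the region of $O$ are inner. By Lemma~\ref{lem:prune} we may assume that $O$ is closed in both.

The edges of $O$ now form the same curves in both smoothings. Erase them. We get a smaller graph with two smoothings having the same matching. Its inner faces are the inner faces of $\Gamma$ that share no edge with $O$. At an erased vertex such a face is opposite to $O$, so its corner there is closed. Hence flips in the smaller graph are flips in $\Gamma$, and induction applies.
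\end{proof}

\subsection{Sliding along the wall}\label{subsec:wall}
Let $\Gamma$ be the frame again. Number the wall points $1,\dots,N$ from the bottom, and let $W_0,\dots,W_N$ be the faces along the wall, with $W_p$ just above the point $p$. The faces $W_1,\dots,W_{N-1}$ are unit squares. Call all other outer faces \emph{rim faces}. Each of them meets one of the other three sides of the rectangle.

Suppose that $\sigma$ matches the wall points $p$ and $p+1$, and that $p+2\le N$. Let $C$ be the curve ending at $p+2$. To \emph{slide} is to pass to a smoothing which matches $p+1$ with $p+2$, matches $p$ with the other end of $C$, and has the same matching otherwise.

\begin{lem}\label{lem:slide}
One can slide by an equivalence in each of the following cases.
\begin{enumerate}
\item $C$ is a wall arc with upper end $p+2$.
\item $C$ is a wall strand, and in some smoothing $\sigma'$ with the same reduced diagram the corresponding strand $C'$ ends at a wall point $\le p$.
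\end{enumerate}
\end{lem}

\begin{proof}
Let $T$ be the tree dual to the non-closed curves of $\sigma$. Its vertices are the components of the complement of these curves, and its edges are the curves. A \emph{height function} is a map $f$ from faces of $\Gamma$ to vertices of $T$ which sends each outer face to the component containing it, and sends faces with a common edge to adjacent vertices.

A height function exists. Send the faces outside all circles to their components. If an outermost circle lies in the component $u$, send the faces inside it to $u$ or to a fixed neighbour of $u$, according to the parity of the number of circles enclosing them.

Conversely, let $f$ be a height function. At each vertex of $\Gamma$, some pair of opposite faces has equal values, since $T$ is a tree. Every smoothing that joins only faces with equal values has the same matching as $\sigma$. Indeed, $f$ labels each edge of $\Gamma$ by an edge of $T$, the label is constant along each curve, and each label occurs at exactly two endpoints.

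Put $u=f(W_{p-1})=f(W_{p+1})$ and $w=f(W_{p+2})$. Let $G'$ and $G$ be the faces immediately to the right of $W_p$ and $W_{p+1}$. Since $f(W_p)$ is a leaf of $T$, we have $f(G')=u$.

Suppose first that $f(G)=w$. Then we can choose a smoothing as above which closes $W_p$ and the upper right corner of $W_{p+1}$. It is equivalent to $\sigma$ by Lemma~\ref{lem:matching}. Its first track contains the factor $0010$, with the letters $0$ at the wall points $p,p+1,p+2$. The move (M2) is the required slide.

Suppose now that $f(G)\ne w$. Root $T$ at $w$, so that $f(G)$ is a child of $u$. Let $Z$ be the set of faces reachable from $G$ by a chain of adjacent faces along which $f$ moves away from the root at every step. If $Z$ contains only inner faces, replace each value of $f$ on $Z$ by its grandparent. The result is a height function, because if $F\in Z$ is adjacent to $F'\notin Z$, then $f(F')$ is the parent of $f(F)$. Its value at $G$ is $w$, and we are done.

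It remains to exclude such a chain $G=F_0,F_1,\dots,F_s$ in which $F_s$ is the only outer face. In $T$, the vertex $f(F_s)$ has distance $s+1$ from $u$ and $s+2$ from $w$. If $F_s=W_m$ with $0<m<N$, all the $F_r$ are unit squares, so $s>|m-p-1|$. But walking along the wall shows that $f(W_m)$ has distance at most $|m-p-1|$ from $u$. So $F_s$ is a rim face, and it lies on the same side of $C$ as $u$.

This is impossible in case (1), as a wall arc encloses no rim face. In case (2), there are $s+2$ curves separating $w$ from $F_s$, the first of which is $C$. None of them is a wall arc, so all belong to the reduced diagram. In $\sigma'$ the face $W_{p+1}$ lies above $C'$, so the corresponding $s+2$ curves of $\sigma'$ separate $W_{p+1}$ from $F_s$. The chain $W_{p+1},F_0,\dots,F_s$ crosses only $s+1$ edges, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:basis}]
Let $\sigma,\sigma'$ have the same reduced diagram. If some wall arc encloses other wall arcs, take an innermost such arc $C$ and apply Lemma~\ref{lem:slide}(1). This lowers the sum of the distances between the ends of wall arcs. So we may assume that in both smoothings every wall arc joins adjacent points.

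Let $x_1<x_2<\cdots$ and $y_1<y_2<\cdots$ be the ends on the wall of the wall strands of $\sigma$ and $\sigma'$. Then $x_r\equiv y_r\equiv r\pmod 2$. If $r$ is the first index at which they differ, say $x_r>y_r$, then $\sigma$ matches $p=x_r-2$ with $p+1$. By Lemma~\ref{lem:slide}(2) we can lower $x_r$ by $2$. Eventually the matchings agree, and Lemma~\ref{lem:matching} applies. So the equivalence classes are given by the reduced diagrams, and Lemma~\ref{lem:moves} completes the proof.
\end{proof}

\section{Classification of irreducible bounded $\aH n$-modules}\label{sec:class}

Apply Lemma~\ref{lem:based} to the $2\ell$ inequalities that define boundedness. It shows that the characters of the irreducible $a$-bounded modules of content $\beta$ form a second basis of $K_a(\beta)$. We shall prove that the two bases coincide.

\subsection{Safe blocks}
Let $b$ be a state. We call the following words \emph{reversible blocks} at $b$:
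\begin{itemize}
\item $j^m$, where $0<j<\ell$ and $m=b_j-b_{j+1}>0$, which interchanges $b_j$ and $b_{j+1}$;
\item $00$, where $b_1=0$;
\item $\ell$, where $b_\ell=2$.
\end{itemize}
All strands of their reduced diagrams are \emph{through strands}, running from bottom to top. A \emph{creation} is a single letter $j$ with $(b_j,b_{j+1})=(2,0)$, or a single letter $0$ with $b_1=0$. It adds a cup or a wall strand at the top. Reversible blocks and creations are called \emph{safe}.

If $\un i$ is $a$-bounded and $s=j^m$ is safe at its final state, the following are immediate.
\begin{itemize}
\item[(S1)] No $a$-bounded word with the same content as $\un i\,s$ ends in $j^{m+1}$.
\item[(S2)] $2^{o(\un i\,s)}=m!\,2^{o(\un i)}$.
\item[(S3)] The reduced diagrams of $\un i$ and $\un i\,s$ determine each other.
\end{itemize}

Say that an $a$-bounded word $\un i$ is \emph{good} if it is a weight of exactly one irreducible $a$-bounded module, and has multiplicity $2^{o(\un i)}$ there. By Proposition~\ref{prop:basis}, this depends only on $a$, the content and the reduced diagram.

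\begin{lem}\label{lem:safe}
If $s$ is safe, then $\un i$ is good if and only if $\un i\,s$ is good.
\end{lem}

\begin{proof}
Let $s=j^m$, and let $\beta$ and $\beta^+$ be the contents of $\un i$ and $\un i\,s$. Define $E:K_a(\beta^+)\to K_a(\beta)$ by $(E\varphi)(\un u)=\varphi(\un u\,s)/m!$. By (S1) and Theorem~\ref{thm:BK}(2), $E$ sends the irreducible characters which it does not kill to distinct irreducible characters. By (S2), (S3) and Proposition~\ref{prop:basis}, $E$ is surjective. So every irreducible character in $K_a(\beta)$ is the image of exactly one in $K_a(\beta^+)$. The lemma now follows from (S2).
\end{proof}

\begin{lem}\label{lem:descent}
Suppose that the reduced diagram of $\un i$ joins the top points of sites $j$ and $j+1$, or that $j=0$ and it joins the top point of site $1$ to the wall. Then $\un i$ is equivalent to a word ending in the creation $j$.
\end{lem}

\begin{proof}
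For $j>0$, use Lemma~\ref{lem:prune} to close the face between the two top points. Then tracks $j$ and $j+1$ both end in $j$, and this letter commutes to the end of the word.

Let $j=0$. If the first track ends in $0$, we are done. Otherwise it ends in the pair $01$. The wall strand from the top of site $1$ separates the highest wall point from all top and bottom points, so that wall point lies on a wall arc. Reversing the pair joins the top of site $1$ to the highest wall point, and joins the two remaining pieces into a wall arc. The reduced diagram is unchanged, so the new word is equivalent to $\un i$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:B}}
We claim that all bounded words are good, for all $a$. We use induction on the number of top and bottom points.

From any state with $m$ entries equal to $1$, reversible blocks lead to the \emph{standard state} $(1^m,2^{\ell-m})$: sort the entries into increasing order, apply $00$ if the first entry is $0$, and repeat. By Lemma~\ref{lem:safe}, we may assume that $\un i$ ends in the standard state. If some top point is not on a through strand, then by planarity either two adjacent top points are joined, or the top point of site $1$ is joined to the wall. Lemmas~\ref{lem:descent} and \ref{lem:safe} then reduce the number of top points.

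Reversing a word from $a$ to $b$ gives a word from $(2-b_j)_j$ to $(2-a_j)_j$ whose diagram is the original one upside down. By Theorem~\ref{thm:BK}(4), this preserves goodness. So the same argument applies to bottom points, and we may assume that the reduced diagram of $\un i$ consists of $m$ through strands.

If $m=\ell$, the word is empty, since a first letter would join a bottom point to the wall or to another bottom point. The empty word is good. If $m<\ell$, there is a cycle of reversible blocks at the standard state. Apply $\ell$, carry the resulting entry $0$ to site $1$, apply $00$, and carry the resulting entry $2$ to site $m+1$. This word $\un c$ has length
\[
1+\big(2(\ell-m-1)+m\big)+2+m=h,
\]
so its content is $\delta$. Let $\un u$ be a product of reversible blocks leading from $a$ to the standard state. For suitable $x,y\ge0$, the words $\un i\,\un c^{\,x}$ and $\un u\,\un c^{\,y}$ have the same content and the same reduced diagram. The second is good by Lemma~\ref{lem:safe}. Hence so is the first, and hence so is $\un i$. This proves the claim.

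By the claim, the irreducible characters in $K_a(\beta)$ have disjoint supports, and each is a sum of distinct $\chi_t$. Since they span $K_a(\beta)$, each is a single $\chi_t$. \qed

\section{Irreducible modules over the finite Hecke-Clifford superalgebra}\label{sec:finite}

\subsection{Basics on partitions}
A partition is \emph{$h$-strict} if only multiples of $h$ are repeated. It is \emph{restricted} if $\la_r-\la_{r+1}\le h$ for all $r$, with strict inequality when $h\mid\la_r$. The residues of the nodes in each row follow the periodic pattern $0,1,\dots,\ell,\dots,1,0$ of period $h$.

A node of residue $j$ is removable (resp.\ addable) if removing (resp.\ adding) it, alone or together with one more node of residue $j$ in its row, gives an $h$-strict partition. Read these nodes from bottom left to top right, writing $-$ for removable and $+$ for addable nodes. This is the \emph{$j$-signature}. Cancel adjacent pairs $+-$ repeatedly, and suppose that $m$ signs $-$ remain. The irreducible $\Hn$-modules $M(\la)$ are labelled by the restricted $h$-strict partitions so that
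\begin{equation}\label{eq:crystal}
\epsilon_j(M(\la))=m,\qquad \tilde e_j^mM(\la)\cong M(\la^-),
\end{equation}
where $\la^-$ is obtained by removing those $m$ nodes; see \cite[\S9]{BK} and \cite[Chapter 22]{K2}.

\subsection{The diagram of a partition}
Given $\xi\in\Xi$, mark each site $j$ as follows:
\[
\begin{array}{c|cc}
 & h-j\notin\xi & h-j\in\xi\\ \hline
j\notin\xi & \circ & 0\\
j\in\xi & 2 & \times
\end{array}
\]
Reading $\circ$ and $\times$ as $1$ gives a state $b$. Put $\mathbf 1=(1,\dots,1)$. We define a reduced diagram $t(\xi)$ from $\mathbf 1$ to $b$. Regard $\circ$ as an opening and $\times$ as a closing bracket, and join matched brackets by cups. Join each unmatched $\times$ to the wall. Join the unmatched $\circ$ to the rightmost bottom points, and join the remaining bottom points to the wall.

The map $\xi\mapsto t(\xi)$ is a bijection onto the reduced diagrams starting at $\mathbf 1$ in which no two bottom points are joined. The number of wall strands in $t(\xi)$ is the number of parts of $\xi$.

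\begin{thm}\label{thm:finite}
Let $\la=(h^d,\xi)$ be restricted, of size $n$. The weights of $M(\la)$ are the $\mathbf 1$-bounded words $\un i$ of length $n$ with reduced diagram $t(\xi)$. Each has $d$ wall arcs and multiplicity $2^{o(\un i)}$. Every $\mathbf 1$-bounded word in which no two bottom points are joined is a weight of one of these modules, and they are all the irreducible $\mathbf 1$-bounded $\Hn$-modules.
\end{thm}

\begin{proof}
We prove the statement about weights and multiplicities by induction on $n$. For $n>0$ we have $\xi\ne\emptyset$, and one of the following cases occurs. Indeed, if the first four fail, then $b=\mathbf 1$ and some site is marked $\times$.
\[
\begin{array}{l|l|l|l}
\text{case}&\text{block }j^m&j\text{-signature}&\text{marks for }\la^-\\ \hline
b_j<b_{j+1}& j^{\,b_{j+1}-b_j} & -\text{ or }{-}{-} &\text{sites $j,j+1$ interchanged}\\
b_\ell=0&\ell&-&\text{site $\ell$ marked }2\\
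b_1=2,\ d>0&00&{-}{-}{+}&\text{site $1$ marked }0\\
b_1=2,\ d=0&0&-&\text{site $1$ marked }\circ\\
\text{sites $j,j+1$ marked }\circ,\times& j&{-}{+}&\text{sites $j,j+1$ marked }2,0\\
\text{site $1$ marked }\times&0&{-}{+}{+}&\text{site $1$ marked }0
\end{array}
\]
Here $\la^-=(h^{d'},\xi')$ is as in \eqref{eq:crystal}, with $d'=d-1$ in the third case and $d'=d$ otherwise. In every case, appending $j^m$ to a word with reduced diagram $t(\xi')$ gives a $\mathbf 1$-bounded word with reduced diagram $t(\xi)$. By induction and Theorem~\ref{thm:B}, there is an irreducible module $L$ with character $\chi_{t(\xi)}$ and with the same content as $\la$.

If $\xi$ has $k$ parts, this content has $n_0=k+2d$, so each weight of $L$ has $d$ wall arcs. We have $\epsilon_j(L)=m$. In the fourth case this holds because a factor $00$ would draw a wall arc, and in the other cases it is (S1). So $\tilde e_j^mL$ is irreducible and $\mathbf 1$-bounded, and it shares a weight with $M(\la^-)$. It is therefore $M(\la^-)$, and $L\cong M(\la)$ by \eqref{eq:crystal} and Theorem~\ref{thm:BK}(2).

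Next, a nonempty $\mathbf 1$-bounded word with no two bottom points joined has reduced diagram $t(\xi)$ for some $\xi$. It begins with $0$, so $\xi\neq\emptyset$. Its content is that of $\xi$ plus $d\delta$ for some $d\in\Z$, and $d\ge0$ because $d$ is the number of wall arcs. So it is a weight of $M(h^d,\xi)$.

Finally, every weight of an $\Hn$-module begins with $0$. If the diagram of an irreducible $\mathbf 1$-bounded module joins two bottom points, it joins two adjacent ones. By Lemma~\ref{lem:descent}, applied upside down, the module then has a weight beginning with some $j\ne0$.
\end{proof}

\subsection{The character formula}
For a strict partition $\mu$, let $\br\mu$ be the sum of the residue words of all standard shifted tableaux of shape $\mu$. There are $g_\mu$ such tableaux \cite[III.8, Example 12]{Mac}. Up to a power of $2$, $\br\mu$ is the character of the reduction of the ordinary irreducible module labelled by $\mu$.

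For $\alpha\in\Z^k$, put $\br\alpha=0$ if $\alpha$ has a negative or a repeated entry. Otherwise put $\br\alpha=\pm\br\mu$, where $\mu$ is the decreasing rearrangement of $\alpha$ with a zero part omitted, and the sign is that of the sorting permutation. For $S=\{r_1>\dots>r_k\}\subseteq\{0,\dots,h-1\}$ and $n=\sum_s r_s+dh$ with $d\in\Z$, put
\[
A_n(S)=(-1)^{(k-1)d}\sum_{\alpha}\br\alpha,
\]
summed over all $\alpha\in\Z^k$ with sum $n$ and $\alpha_s\equiv r_s\pmod h$. For other $n$ put $A_n(S)=0$. If $\eta\in\Xi$, the coefficients of $A_n(\eta)$ add up to $G_n(\eta)$.

\begin{defn}\label{def:fit}
Let $\eta,\xi\in\Xi$ have the marks $0$ and $2$ in the same places, and write the marks of $\eta$ at the top of $t(\xi)$. We say that $\eta$ \emph{fits} $\xi$ if
\begin{itemize}
\item each cup joins a $\circ$ and a $\times$, in either order;
\item each through strand ends in $\circ$;
\item the first, third, fifth, \dots\ of the top points joined to the wall, counted from the left, are marked $\times$.
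\end{itemize}
Put $m_{\eta\xi}=1$ if $\eta$ fits $\xi$, and $m_{\eta\xi}=0$ for all other pairs in $\Xi$.
\end{defn}

Clearly $\xi$ fits $\xi$. If $\eta\ne\xi$ fits $\xi$, then $|\eta|\le|\xi|$, and the sum of the positions marked $\times$ is smaller for $\eta$ than for $\xi$. So $(m_{\eta\xi})$ is unitriangular. Let $(c_{\xi\eta})$ be its inverse.

We shall also use \emph{colourings} of a bounded word. In a colouring, every particle is red or blue, and no site ever holds two particles of the same colour. Thus each letter $j<\ell$ adds or moves a particle of a chosen colour, and the letter $\ell$ removes one particle of each colour. Orient red vertical segments upwards and red horizontal segments to the right, and orient blue segments the opposite way. At a junction the two segments have the same colour if the site passes between $0$ and $1$ particles, and different colours if it passes between $1$ and $2$. In each case this says exactly that their orientations agree. Hence
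\begin{equation}\label{eq:orient}
\text{colourings of a word correspond to orientations of its diagram.}
\end{equation}

\begin{thm}\label{thm:char}
For $n>0$ and $\eta\in\Xi$, we have
\[
A_n(\eta)=\sum m_{\eta\xi}\,2^{-d}\ch M(h^d,\xi),
\]
summed over the restricted partitions $(h^d,\xi)$ of $n$ with $\xi\in\Xi$. Consequently
\[
\ch M(h^d,\xi)=2^d\sum_{\eta\in\Xi}c_{\xi\eta}A_n(\eta).
\]
\end{thm}

\begin{proof}
Let $e_j$ delete a final letter $j$ from a word, and kill words with a different final letter. For $r\in\Z$, let $\res(r)$ be the residue of the $r$-th node of a row, extended periodically. Let $\varepsilon_s$ be the $s$-th unit vector. Removing the last entry of a tableau gives
\[
e_j\br\alpha=\sum_{s:\ \res(\alpha_s)=j}\br{\alpha-\varepsilon_s},
\]
with one exception. If $j=0$ and $\alpha$ has entries $1$ and $0$, there is an additional term in which both are deleted. For the tuples in $A_n(S)$ these two entries come last, so this term has sign $+$.

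Regard $S$ as a subset of $\Z/h$, and sum over $\alpha$. If $r_s-1\in S$, the terms $\br{\alpha-\varepsilon_s}$ cancel by antisymmetry. Replacing $r_k=0$ by $h-1$ lowers $d$ by one and costs the sign $(-1)^{k-1}$ of a cycle. Therefore
\[
e_jA_n(S)=\sum_{\substack{r\in S,\ r-1\notin S\\ \res(r)=j}}A_{n-1}\big((S\setminus\{r\})\cup\{r-1\}\big)+A_{n-1}(S\setminus\{0,1\}),
\]
where the last term is present only if $j=0$ and $0,1\in S$. Also, $A_0(S)$ is the empty word if $S=\emptyset$ or $S=\{0\}$, and is zero otherwise.

So the coefficient of $\un i$ in $A_n(\eta)$ counts the ways to reach $\eta$ from $\emptyset$ or $\{0\}$ by the following steps. A letter $j$ moves an element from $r-1$ to a vacant position $r$ with $\res(r)=j$. A letter $0$ may instead insert both $0$ and $1$, if both are vacant.

Put a red particle on site $j$ if $j\in S$, and a blue particle if $h-j\notin S$. Our sequences of steps become colourings of $\un i$ which start with one blue particle on every site. They end with red at the marks $\times$ of $\eta$ and blue at its marks $\circ$. There is one more constraint. Each letter $0$ changes whether $0\in S$, and it can add a blue particle only if $0\notin S$ beforehand. Since $0\notin\eta$, this says that the first, third, fifth, \dots\ wall points from the top are red.

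We count these colourings by \eqref{eq:orient}. There are none unless $\un i$ is $\mathbf 1$-bounded with no two bottom points joined. So let $\un i$ be a weight of $M(h^d,\xi)$, by Theorem~\ref{thm:finite}. Each circle has two orientations. The ends of a wall arc have positions of opposite parity and have opposite colours, so each wall arc has exactly one allowed orientation. A wall strand from the bottom is red at the wall, which is always allowed. The $s$-th wall strand from the top meets the wall at a position congruent to $s$ modulo $2$, counted from the top, and has the same colour at both ends. The number of colourings is thus $m_{\eta\xi}2^{o(\un i)-d}$. This proves the first formula, and the second follows by inversion.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:A}}
Part (1) is Theorem~\ref{thm:finite}. Since $n_0=k+2d$, the dimension of $M(\la)$ is $2^{n-\lfloor k/2\rfloor-d}$ times the sum of the coefficients of its character. So (2) follows from Theorem~\ref{thm:char}.

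In (3), no site is marked $\times$, so $\xi$ fits only itself and $A_n(\xi)=2^{-d}\ch M(\la)$. It remains to compute $G_n(\xi)$. Schur's Pfaffian identity \cite[III.8, Example 5]{Mac} says that
\[
\Delta(x):=\prod_{r<s}\frac{x_r-x_s}{x_r+x_s}=\sum_{P}\operatorname{sgn}(P)\prod_{(r,s)\in P}\frac{x_r-x_s}{x_r+x_s},
\]
where $P$ runs over the sets of $\lfloor k/2\rfloor$ disjoint pairs $r<s$. The case of odd $k$ follows from the even case by setting one variable equal to $0$. We also have
\[
\frac{x-y}{x+y}\,e^{z(x+y)}=\frac{x-y}{x+y}+\sum_{\substack{u,v\ge0\\ u+v>0}}\frac{u-v}{u+v}\,\frac{x^uy^vz^{u+v}}{u!\,v!}.
\]
Expand $x^{-\xi}\Delta(x)e^{z(x_1+\dots+x_k)}$ by these identities, and average over $k$-tuples of $h$-th roots of unity. For each pair $(r,s)$, the first term on the right is homogeneous of degree $0$, so it contributes nothing because $h\nmid\xi_r+\xi_s$. Applying Schur's identity once more, we find that the average is
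\[
\sum_{\gamma\in\Z_{\ge0}^k}g_{\xi+h\gamma}\,\frac{z^{|\xi+h\gamma|}}{|\xi+h\gamma|!}.
\]
Comparing coefficients of $z^n$ proves (3). \qed

\begin{example}
Let $h=5$ and $n=10$. The partitions $(4,1)$, $(3,2)$ and $(4,3,2,1)$ have the marks $\times\circ$, $\circ\times$ and $\times\times$. The first fits all three, and each of the other two fits only itself. We have
\begin{gather*}
G_{10}(4,1)=g_{(6,4)}-g_{(9,1)}=34,\qquad G_{10}(3,2)=g_{(7,3)}-g_{(8,2)}=21,\\
G_{10}(4,3,2,1)=12.
\end{gather*}
So $M(5,3,2)$, $M(4,3,2,1)$ and $M(5,4,1)$ have dimensions $2^9\cdot21$, $2^8\cdot12$ and $2^9(34-21-12)=2^9$. The last one is the basic spin module.
\end{example}

\section{Schur $Q$-positivity}\label{sec:Q}

Fix $\la/\mu$ and $\rho/\pi$ as in Theorem~\ref{thm:C}. We work in the degenerate case, with $h$ a prime larger than $2(|\la|+|\rho|)+1$, and only in ranks $n\le|\la|+|\rho|$.

\subsection{The characteristic map}
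In these ranks $\Hn$ is semisimple and has the same representation theory as in characteristic zero. We recall it from \cite{WW}. The irreducible module $S(\kappa)$ attached to a strict partition $\kappa$ with $k$ parts has a weight space of dimension $2^{n-\lfloor k/2\rfloor}$ for each standard shifted tableau. The characteristic map
\[
[S(\kappa)]\longmapsto2^{-\lfloor k/2\rfloor}Q_\kappa
\]
turns induction of outer tensor products into the product of symmetric functions. By Frobenius reciprocity, it turns restriction into the coproduct.

For an $\aH n$-module $M$, put $\Ch M=\sum_{\un i}\dim M_{\un i}\,[\un i]$. By Theorem~\ref{thm:BK}(1), there is a linear map $\Psi$ on $\bigoplus_\beta K(\beta)$ which sends $\Ch M$ to the characteristic of the restriction of $M$ to $\Hn$. Restriction to the finite superalgebras commutes with parabolic induction and restriction. So $\Psi$ turns the shuffle product $*$ into the product, and deconcatenation into the coproduct. By Theorem~\ref{thm:B},
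\begin{equation}\label{eq:pos}
\text{each $\Psi(\chi_t)$ is a nonnegative combination of Schur $Q$-functions.}
\end{equation}

Let $\br{\la/\mu}$ be the sum of the residue words of the standard shifted tableaux of shape $\la/\mu$. Deconcatenation sends $\br\la$ to $\sum_\mu\br\mu\otimes\br{\la/\mu}$, and the coproduct sends $Q_\la$ to $\sum_\mu Q_\mu\otimes Q_{\la/\mu}$. The $\br\mu$ are linearly independent, and $\Psi\br\kappa=2^{-|\kappa|}Q_\kappa$. It follows that $\br{\la/\mu}$ lies in the domain of $\Psi$, and
\begin{equation}\label{eq:skew}
\Psi\br{\la/\mu}=2^{|\mu|-|\la|}\,Q_{\la/\mu}.
\end{equation}

\subsection{Proof of Theorem~\ref{thm:C}}
Put a red particle on site $j$ for each part $j$ of $\mu$, and a blue particle for each part $j$ of $\pi$. Let $a$ be the resulting state. A standard shifted tableau of shape $\la/\mu$ is a way of moving the red particles from $\mu$ to $\la$, and likewise for $\rho/\pi$ and the blue particles. So the coefficient of a word in $\br{\la/\mu}*\br{\rho/\pi}$ is the number of its colourings that lead from $(\mu,\pi)$ to $(\la,\rho)$. The letter $\ell$ does not occur.

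Every circle and every wall arc has two orientations. By \eqref{eq:orient},
\begin{equation}\label{eq:product}
\br{\la/\mu}*\br{\rho/\pi}=\sum_t\chi_t,
\end{equation}
where the content is that of the left side, and $t$ runs over the reduced diagrams of $a$-bounded words which can be oriented to agree with these colours at the bottom and the top. The same formula holds for the shapes $(\la\vee\rho)/(\mu\vee\pi)$ and $(\la\wedge\rho)/(\mu\wedge\pi)$, with the same $a$ and the same content.

Let $t$ occur in \eqref{eq:product}. Define an integer $H$ on each region of $t$ by putting $H=0$ along the right side of the rectangle, and requiring $H$ to be one larger on the left of each oriented strand than on its right. Write $\la'_j$ for the number of parts of $\la$ that are at least $j$. Just to the left of site $j$, the value of $H$ is $\la'_j-\rho'_j$ at the top and $\mu'_j-\pi'_j$ at the bottom.

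The function $|H|$ also changes by $\pm1$ across each strand, so it comes from another orientation of $t$. We have
\[
|\la'_j-\rho'_j|=(\la\vee\rho)'_j-(\la\wedge\rho)'_j,
\]
and similarly at the bottom. So the new orientation agrees with the colours of the second pair of shapes. Hence
\[
\br{(\la\vee\rho)/(\mu\vee\pi)}*\br{(\la\wedge\rho)/(\mu\wedge\pi)}-\br{\la/\mu}*\br{\rho/\pi}
\]
is a sum of distinct $\chi_t$. Apply $\Psi$, and use \eqref{eq:pos} and \eqref{eq:skew}. \qed

\begin{rem}
Let $\kappa_1\ge\kappa_2\ge\cdots$ be the parts of $\la$ and $\rho$ taken together. Replace $|H|$ in the proof by the remainder of $H$ modulo $2$. This shows that
\[
Q_{(\kappa_1,\kappa_3,\dots)}\,Q_{(\kappa_2,\kappa_4,\dots)}-Q_\la Q_\rho
\]
is also a nonnegative combination of Schur $Q$-functions.
\end{rem}

\end{document}
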